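\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\R{\mathbf{R}}
\newcommand\Q{\mathbf{Q}}
\newcommand\E{\mathbf{E}}
\newcommand\eps{\varepsilon}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\Supp{\operatorname{Supp}}
\newcommand\jx{\langle\xi\rangle}

\numberwithin{equation}{section}

\begin{document}

\title[S\'ark\"ozy for hypersurfaces]{On the continuous S\'ark\"ozy problem for hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d \geq 5$. A Borel set in $\R^d$ in which no two distinct points differ by a vector $(x,|x|^2)$ has Hausdorff dimension at most $d-1$. This is sharp, and it fails for $d = 3,4$. More generally, for a smooth hypersurface through the origin whose second fundamental form there is nondegenerate of signature $(p,q)$, $p \geq q$, the critical dimension equals $p$ if and only if $p - q \geq 4$.
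\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\part{Introduction}

\section{Introduction}

Given a set $\Sigma \subset \R^d$ containing the origin, say that $E \subset \R^d$ \emph{avoids} $\Sigma$ if no two distinct points of $E$ differ by an element of $\Sigma$. Write $\Delta(\Sigma)$ for the supremum of the Hausdorff dimensions of Borel sets avoiding $\Sigma$. The continuous S\'ark\"ozy problem is to find $\Delta(\Sigma)$ when $\Sigma$ is curved. It originates with Kuca, Orponen and Sahlsten \cite{kos}, who proved that
\[ \Delta\big(\{(x,x^2) : x \in \R\}\big) \leq 2 - \eps \]
for some $\eps > 0$, and raised the question of the optimal dimensional hypothesis. Bruce and Pramanik \cite{bp} took the problem to higher dimensions, showing that
\[ \Delta(\Gamma) \leq d - \eps \]
for every smooth curve $\Gamma \subset \R^d$ of finite type at the origin, with $\eps > 0$ depending on $d$ and the type. They note that their $\eps$ is not optimal. See \cite{zhu} for related work on three-point patterns.

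A hypersurface with nonzero Gaussian curvature at the origin contains a curve of finite type, so it too satisfies $\Delta(\Sigma) \leq d - \eps$. I know of no better bound in the literature, and of no such hypersurface for which the value of $\Delta(\Sigma)$ has been published. Our main theorem gives the exact value for all positively curved hypersurfaces in dimension at least five, and for a large class of others.

Throughout the paper $d \geq 3$, and $\Sigma \subset \R^d$ is a smooth embedded hypersurface through $0$. We say that it has \emph{signature} $(p,q)$ if $p$ of its principal curvatures at $0$ are positive and the other $q = d-1-p$ are negative, the normal being oriented so that $p \geq q$.

\begin{theorem}\label{main}
If $\Sigma$ has signature $(p,q)$ with $p \geq q + 4$, then $\Delta(\Sigma) = p$.
\end{theorem}

The inequality $\Delta(\Sigma) \geq p$ is trivial in every signature: the tangent plane at $0$ has a $p$-dimensional subspace which, near the origin, meets $\Sigma$ only at $0$. The theorem asserts that no fractal does better than a small ball in this subspace.

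Thus the paraboloid $\{(x,|x|^2)\}$ has $\Delta = d-1$ when $d \geq 5$. Applied to spheres through the origin, the theorem shows that if $d \geq 5$ and $E \subset \R^d$ is a Borel set of dimension greater than $d-1$ then, for \emph{every} $v \neq 0$, the equation $|z - z' - v| = |v|$ has a solution with $z,z' \in E$ distinct. In the other direction, when $p = q+4$ the critical dimension is only $\frac{1}{2}(d+3)$.

The number $4$ cannot be reduced. In each of the remaining signatures there are sets, of arithmetic origin, which are larger than the linear example.

\begin{theorem}\label{small-sig}
If $\Sigma$ has signature $(p,q)$ with $p \leq q+3$, then
\[ \min\Big(\frac{d+3}{2}, \frac{3d+1}{4}\Big) \leq \Delta(\Sigma) \leq q + 4. \]
In particular, $\Delta(\Sigma) > p$.
\end{theorem}

The upper bound here says nothing when $p \leq 3$. For the two positively curved cases left out by Theorem \ref{main}, however, the lower bound is correct to within $\frac{1}{100}$.

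\begin{theorem}\label{low-dim}
Suppose that $\Sigma$ has signature $(d-1,0)$. Then
\[ 2.5 \leq \Delta(\Sigma) \leq 2.51 \quad (d = 3), \qquad 3.25 \leq \Delta(\Sigma) \leq 3.26 \quad (d = 4). \]
\end{theorem}

I have not been able to find the exact value of $\Delta(\Sigma)$ in any case with $p \leq q+3$. It seems plausible that it is the lower bound in Theorem \ref{small-sig}.

Let us comment on the method. By arguments going back to Falconer \cite{falconer} and to Mattila and Sj\"olin \cite{ms}, the Fourier integral which counts differences lying on a fixed piece of $\Sigma$ converges once $\dim E > \frac{1}{2}(d+1)$. The difficulty is to show that it does not vanish. In \cite{kos,bp} this is done by passing to an anisotropic box on which a measure supported on $E$ is nearly uniform, and that step requires $\dim E$ to be very close to $d$. We also rescale by such boxes, but the nonvanishing comes from a weight on $\Sigma$ whose cosine transform is non-negative at every frequency. For sets of integers this is the van der Corput method of Kamae and Mend\`es France \cite{kmf} and Ruzsa \cite{ruzsa}. As in Green's construction for the shifted primes \cite{green}, the weight has a singularity at the origin, whose slowly decaying transform outweighs the oscillatory terms.

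The lower bound in Theorem \ref{small-sig} adapts two known devices. One is the use of trace-zero integers in a totally real field to keep away from a parabola, which to my knowledge is due to Pohoata \cite{pohoata}. The other is the random perturbation of self-affine sets, due to Jordan, Pollicott and Simon \cite{jps}.

\emph{Notation.} We put $n := d - 1 = p+q$ and write points of $\R^d$ as $(x,y)$, with $x = (x_+,x_-) \in \R^p \times \R^q$ and $y \in \R$. Set
\[ Q(x) := |x_+|^2 - |x_-|^2, \qquad T_r(x,y) := (rx, r^2y). \]
A $u \times v$ \emph{box} is a translate of $[0,u)^n \times [0,v)$. Hausdorff dimension is denoted by $\dim$, and the Fourier transform is $\widehat{\nu}(\zeta) := \int e^{-i\zeta \cdot z}\, d\nu(z)$, where on $\R^d$ we write $\zeta = (\xi,\eta)$. We abbreviate $2 + |\xi|$ to $\jx$. Implied constants may always depend on $\Sigma$.

The quantity $\Delta(\Sigma)$ is unchanged by invertible linear maps. It depends only on the part of $\Sigma$ near $0$, since any set is a countable union of pieces of small diameter. We therefore assume from now on that $\Sigma$ is the graph, over a neighbourhood of $0$, of a smooth function
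\begin{equation}\label{normal-form} \phi(x) = Q(x) + O(|x|^3). \end{equation}

\section{Positive-definite weights}\label{sec2}

All of our upper bounds come from weights of the following kind. Call a locally integrable tempered function $W$ on $\R^n$ \emph{positive-definite} if $\int Wg \geq 0$ for every Schwartz function $g$ with $\widehat{g} \geq 0$.

\begin{definition}\label{admissible}
Let $0 < s \leq \frac{n}{2}$. An \emph{admissible weight of order $s$} is a smooth even function $w : \R^n \setminus \{0\} \rightarrow [0,\infty)$ such that
\begin{enumerate}
\item $w$ is homogeneous of degree $s - n$, and is positive where $Q > 0$;
\item for each $\eta \in \R$, the function
\[ W_\eta(x) := 1_{Q(x) > 0}\, w(x) \cos(\eta Q(x)) \]
is positive-definite.
\end{enumerate}
\end{definition}

\begin{proposition}\label{criterion}
If there is an admissible weight of order $s$, then
\[ \Delta(\Sigma) \leq \min\big(n + 2 - s,\; n + 1 - \tfrac{1}{2}s\big). \]
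\end{proposition}

\begin{theorem}\label{weights}
An admissible weight of order $s$ exists in each of the following cases:
\begin{enumerate}
\item $p \geq q+4$ and $s = q+2$;
\item $q = 0$, $n \in \{2,3\}$ and $s = \frac{n}{2} - \frac{1}{50}$.
\end{enumerate}
\end{theorem}

The nontrivial lower bounds are contained in the next statement.

\begin{proposition}\label{lower}
In every signature, $\Delta(\Sigma) \geq \min(\frac{n}{2} + 2, \frac{3n}{4} + 1)$.
\end{proposition}

\begin{proof}[Deduction of Theorems \ref{main}, \ref{small-sig} and \ref{low-dim}]
By \eqref{normal-form}, a small ball in the subspace $\{x_- = 0,\, y = 0\}$ avoids $\Sigma$, so $\Delta(\Sigma) \geq p$. If $p \geq q+4$, then Proposition \ref{criterion} and Theorem \ref{weights} (1) give $\Delta(\Sigma) \leq n + 2 - (q+2) = p$. This is Theorem \ref{main}.

Now suppose that $p \leq q+3$. The lower bound in Theorem \ref{small-sig} is Proposition \ref{lower}. It exceeds $p$: for $n \geq 4$ it equals $\frac{n}{2} + 2$, whilst $p \leq \frac{n+3}{2}$, and for $n \leq 3$ it exceeds $n$. For the upper bound, adjoin a variable $v \in \R^{q+4-p}$. If $E$ avoids $\Sigma$, then the copy of $E$ lying in $\{v = 0\}$ avoids the graph of $\phi(x) + |v|^2$. That graph has signature $(q+4,q)$, so $\dim E \leq q+4$ by Theorem \ref{main}.

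Finally, Theorem \ref{low-dim} follows from Proposition \ref{lower}, Proposition \ref{criterion} and Theorem \ref{weights} (2), since there $n + 1 - \frac{1}{2}s = \frac{3n}{4} + 1 + \frac{1}{100}$.
\end{proof}

\emph{Remark.} Adjoining variables also deals with vanishing curvatures. Suppose that the Hessian of $\phi$ has $p$ positive, $q \leq p-4$ negative and $l$ zero eigenvalues, with $x_0 \in \R^l$ the null coordinates. The graph of $\phi(x) + v \cdot x_0$, $v \in \R^l$, has signature $(p+l,q+l)$. Hence $\Delta(\Sigma) \leq p + l = d - 1 - q$.

\section{Outline of the argument and plan of the paper}

\subsection{Outline of the argument}

Suppose for simplicity that $\phi = Q$, and let $\nu$ be a probability measure on a set avoiding $\Sigma$. Lift the density $1_{Q > 0}\, w$ to a measure $\sigma$ on $\Sigma$. Away from the origin, $\sigma$ gives no mass to differences of points in the support of $\nu$, and so one expects that
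\begin{equation}\label{formal} \int \Re\, \widehat{\sigma}(\zeta)\, |\widehat{\nu}(\zeta)|^2\, d\zeta = 0. \end{equation}
Condition (2) of Definition \ref{admissible} says that $\Re\, \widehat{\sigma} \geq 0$, and this contradicts \eqref{formal}.

To justify \eqref{formal} we need $\nu$ to give mass $O(r^a)$ to each $r \times r^2$ box, for a suitable $a$. The contribution of a single dyadic piece of $\sigma$ converges if $a > \frac{n}{2} + 2$, and the pieces can be summed down to the origin if $a > n + 2 - s$. We therefore want $s$ to be large. On the other hand, it is the singularity of $w$ which produces positivity, and this weakens as $s$ grows.

In $\R^4$ the two demands can be met with no loss at all. Up to a positive constant, the Fourier transform of $|x|^{-2}\cos(\eta|x|^2)$ is
\[ \frac{1 - \cos(|\xi|^2/4\eta)}{|\xi|^2}. \]
Here the $1$ comes from the singularity and the cosine from a stationary point, and the two have exactly the same amplitude. If $p \geq q+4$, then $\R^n$ has subspaces $\R^4 \oplus \R^q$ on which $Q$ is the Euclidean form of the first summand. On each of them we take the four-dimensional weight, extended to be constant in the $q$ null directions. Averaging over the subspaces produces the weight $1_{Q > 0}|x_+|^{2-p}$, of order $q+2$.

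Two technical points remain. First, this weight jumps across the cone $Q = 0$, so that $\widehat{\sigma}$ decays too slowly in $\eta$. Fortunately the leading term is imaginary, and we need only the real part. Second, both this cancellation and the positivity are special to the quadric. We therefore begin by replacing $\nu$ with a limit of its dilates, using only smooth weights, and introduce the jump after $\phi$ has become $Q$.

\subsection{Plan of the paper}

Part \ref{part2} proves Proposition \ref{criterion}. Section \ref{sec4} contains the Fourier estimates and Section \ref{sec5} the limiting argument. Part \ref{part3} is independent of Part \ref{part2}. The weights of Theorem \ref{weights} are built in Section \ref{sec6}, and the sets of Proposition \ref{lower} in Section \ref{sec7}. A numerical inequality, needed only for Theorem \ref{low-dim}, is left to Appendix \ref{appA}.

\part{From weights to differences}\label{part2}

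\section{Fourier estimates}\label{sec4}

For $b \in C_c^\infty(\R^n \setminus \{0\})$ and a smooth real function $f$, put
\[ G_{f,b}(\xi,\eta) := \int b(x)\, e^{i(\xi \cdot x + \eta f(x))}\, dx. \]
Write $\phi_k(x) := 4^k\phi(2^{-k}x)$ and $\phi_\infty := Q$. By \eqref{normal-form}, $\phi_k \rightarrow Q$ with all derivatives on $\{|x| \leq 3\}$. We may thus fix $k_0$ so that, for $k_0 \leq k \leq \infty$,
\begin{equation}\label{expanding} |\nabla\phi_k(x) - \nabla\phi_k(x')| \geq |x - x'| \qquad (|x|,|x'| \leq 2). \end{equation}

\subsection{Oscillatory integrals}

In the next two lemmas $b$ is supported in $\{\frac{1}{2} \leq |x| \leq 2\}$, and the implied constants depend on $b$ only through bounds for finitely many of its derivatives. The first lemma is standard; we give the proof to make the uniformity clear.

\begin{lemma}\label{smooth-decay}
Uniformly for $k_0 \leq k \leq \infty$,
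\[ |G_{\phi_k,b}(\xi,\eta)| \ll \jx^{-n/2}\big(1 + |\eta|/\jx\big)^{-3}. \]
\end{lemma}
\begin{proof}
Write $f = \phi_k$. Since $\nabla f(0) = 0$, \eqref{expanding} shows that $|\nabla f| \asymp 1$ on the support of $b$. Unless $|\xi| \asymp |\eta|$, the phase therefore has gradient $\gg |\xi| + |\eta|$, and integration by parts gives decay faster than any power of $|\xi| + |\eta|$. In the remaining case we use
\[ |G_{f,b}(\xi,\eta)|^2 \leq \int \Big| \int b(x+h)\overline{b(x)}\, e^{i\eta(f(x+h) - f(x))}\, dx \Big|\, dh. \]
On the support of the inner integrand, $f(x+h) - f(x)$ has gradient at least $|h|$, and all its derivatives are $O(|h|)$. So the inner integral is $O((1 + |\eta||h|)^{-n-1})$, whence $|G_{f,b}|^2 \ll \min(1,|\eta|^{-n})$.
\end{proof}

To approximate the jump at $Q = 0$ we use, for $\theta > 0$, the smooth function
\begin{equation}\label{h-def} h_\theta(t) := \frac{1}{2} + \frac{1}{\pi}\arctan\frac{t}{\theta} = \frac{1}{2} + \frac{1}{\pi}\int_0^\infty e^{-\theta\tau}\, \frac{\sin \tau t}{\tau}\, d\tau. \end{equation}
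Define also
\[ M(\xi,\eta) := \jx^{-n/2}(\log\jx)\big(1 + |\eta|/\jx\big)^{-2}. \]

\begin{lemma}\label{jump-decay}
If $b$ is real and even then, uniformly for $\theta > 0$,
\[ \Big| \int b(x)\, h_\theta(Q(x)) \cos(\eta Q(x)) \cos(\xi \cdot x)\, dx \Big| \ll M(\xi,\eta). \]
\end{lemma}
\begin{proof}
Fix $\xi$, put $R := \jx$, and let
\[ S(u) := \Im\, G_{Q,b}(\xi,u) = \int b(x)\sin(uQ(x))\cos(\xi \cdot x)\, dx. \]
This is an odd function of $u$. Lemma \ref{smooth-decay}, applied to $b$ and to $bQ$, gives
\begin{equation}\label{S-bound} |S(u)| + |S'(u)| \ll R^{-n/2}(1 + |u|/R)^{-3}. \end{equation}
By \eqref{h-def}, the integral in the statement is
\[ \frac{1}{2}\Re\, G_{Q,b}(\xi,\eta) + \frac{1}{2\pi}\, \mathrm{p.v.}\!\int S(u)\kappa(u - \eta)\, du, \qquad \kappa(u) := \frac{e^{-\theta|u|}}{u}. \]
The first term is acceptable by Lemma \ref{smooth-decay}. For the second, note that $\kappa$ is odd, and that $|\kappa(u)| \leq |u|^{-1}$ and $|\kappa'(u)| \leq u^{-2}$ whatever the value of $\theta$. In particular the range $|u - \eta| \leq 1$ contributes at most twice the supremum of $|S'|$ on that range.

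If $|\eta| \leq R$, it follows at once from \eqref{S-bound} that the principal value is $O(R^{-n/2}\log R)$. If $|\eta| > R$, the same reasoning bounds the contribution of $|u| \geq \frac{1}{2}|\eta|$ by
\[ \ll R^{-n/2}(R/|\eta|)^3\log|\eta| \ll R^{-n/2}(R/|\eta|)^2\log R. \]
On $|u| < \frac{1}{2}|\eta|$, the oddness of $S$ lets us replace $\kappa(u-\eta)$ by $\kappa(u - \eta) - \kappa(-\eta)$, which is $O(|u|\eta^{-2})$. This range thus contributes
\[ \ll \eta^{-2}\int |uS(u)|\, du \ll R^{-n/2}(R/|\eta|)^2. \qedhere \]
\end{proof}

\subsection{An energy estimate}

We call a probability measure $\nu$ on $\R^d$ \emph{$(a,C)$-regular} if $\nu(B) \leq Cr^a$ for every $r \times r^2$ box $B$ with $r \leq 1$.

\begin{lemma}\label{energy}
Let $a > \frac{n}{2} + 2$ and let $\nu$ be $(a,C)$-regular. Then for all $j \geq 0$
\[ \int M(2^{-j}\xi, 4^{-j}\eta)\, |\widehat{\nu}(\xi,\eta)|^2\, d\xi\, d\eta \ll_{a,C} 2^{j(n+2-a)}. \]
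For fixed $j$, $a$ and $C$, the part of the integral with $|\zeta| > Z$ tends to zero as $Z \rightarrow \infty$, uniformly in $\nu$.
\end{lemma}
\begin{proof}
Let $\psi$ be the uniform probability density on a $u \times v$ box. Then $|\widehat{\psi}| \gg 1$ for $|\xi| \leq 1/u$, $|\eta| \leq 1/v$. By Plancherel's theorem and the bound $\Vert \nu \ast \psi \Vert_2^2 \leq \Vert \nu \ast \psi \Vert_\infty$, we get
\begin{equation}\label{box-energy} \int_{|\xi| \leq 1/u,\ |\eta| \leq 1/v} |\widehat{\nu}|^2 \ll u^{-n}v^{-1}\sup_B \nu(B), \end{equation}
the supremum being over $u \times v$ boxes. Now
\[ M(\xi,\eta) \ll \sum_{R,L} R^{-n/2}(\log 2R)\, L^{-2}\, 1_{|\xi| \leq R,\ |\eta| \leq RL}, \]
where $R$ and $L$ run over $1,2,4,\dots$. For the term $(R,L)$ apply \eqref{box-energy} with $u = 2^{-j}/R$ and $v = 4^{-j}/RL$. As $v \leq Ru^2$, a $u \times v$ box is covered by $R$ boxes of size $u \times u^2$, and so has measure at most $CRu^a$. Hence the integral in the lemma is
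\[ \ll_C 2^{j(n+2-a)}\sum_{R,L} R^{\frac{n}{2} + 2 - a}(\log 2R)\, L^{-1}, \]
and the double series converges. Only terms with $RL \gg 4^{-j}Z$ meet the region $|\zeta| > Z$, which gives the last assertion.
\end{proof}

\section{Proof of the criterion}\label{sec5}

In this section we prove Proposition \ref{criterion}. Let $w$ be admissible of order $s$, and suppose for a contradiction that a Borel set avoiding $\Sigma$ has dimension greater than $t$, where
\[ t > \min\big(n + 2 - s,\; n + 1 - \tfrac{1}{2}s\big). \]
By Frostman's lemma \cite[Theorem 8.8]{mattila}, it has a compact subset $E$ carrying a probability measure $\mu$ which gives mass $O(r^t)$ to every ball of radius $r$. An $r \times r^2$ box lies in one ball of radius $O(r)$, and is also covered by $O(r^{-n})$ balls of radius $r^2$. Its measure is therefore $O(r^{a'})$, where
\[ a' := \max(t, 2t - n) > n + 2 - s. \]
Fix $a$ with $n + 2 - s < a < a'$. Since $s \leq \frac{n}{2}$, we have $a > \frac{n}{2} + 2$.

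\subsection{Passing to the quadric}

\begin{lemma}\label{blow-up}
There is a probability measure $\nu$, which is $(a,C)$-regular for some $C$, such that
\begin{equation}\label{vanishing} \int G_{Q,b}(\zeta)\, |\widehat{\nu}(\zeta)|^2\, d\zeta = 0 \end{equation}
whenever $b$ is smooth and supported in $\{2^{-j-1} \leq |x| \leq 2^{1-j}\}$ for some $j \geq 0$.
\end{lemma}
\begin{proof}
By a box of generation $k$ we mean one of the $2^{-k} \times 4^{-k}$ boxes in the standard grid; these grids are nested. For such a box, $2^{ka}\mu(B) \ll 2^{-k(a'-a)}$. Consequently, for each $l \geq k_0$ the quantity $2^{ka}\mu(B)$ attains a positive maximum among boxes of generation at least $l$, say at a box $B_l$ of generation $k_l$.

Restrict $\mu$ to $B_l$, normalise it, and move it to $[0,1]^d$ by a translation followed by $T_{2^{k_l}}$. Call the result $\nu_l$. By maximality, $\nu_l$ gives mass at most $2^{-ka}$ to each box of generation $k \geq 0$, so the $\nu_l$ are $(a,C)$-regular with a common $C$. Moreover, the support of $\nu_l$ avoids the graph of $\phi_{k_l}$. Along a subsequence, the $\nu_l$ converge weakly to a probability measure $\nu$, which is $(a,C)$-regular after enlarging $C$.

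Now fix $b$ and $j$. The substitution $x \mapsto 2^{-j}x$ turns $\phi_k$ into $4^{-j}\phi_{k+j}$, so Lemma \ref{smooth-decay} gives
\begin{equation}\label{dominate} |G_{\phi_k,b}(\xi,\eta)| \ll_b M(2^{-j}\xi,4^{-j}\eta) \qquad (k_0 \leq k \leq \infty). \end{equation}
Let $\psi \in C_c^\infty(\R^d)$ have integral $1$, set $\psi_\eps(z) := \eps^{-d}\psi(z/\eps)$, and let $\tilde\nu_l$ be the reflection of $\nu_l$ in the origin. By Fourier inversion,
\[ \int G_{\phi_{k_l},b}(\zeta)\, |\widehat{\nu}_l(\zeta)|^2\, \widehat{\psi}(\eps\zeta)\, d\zeta = (2\pi)^d \int b(x)\, (\nu_l \ast \tilde\nu_l \ast \psi_\eps)(x,\phi_{k_l}(x))\, dx. \]
The graph of $\phi_{k_l}$ over $\Supp b$ is compact and does not contain $0$, so it is at positive distance from $\Supp\nu_l - \Supp\nu_l$. The right side therefore vanishes for small $\eps$. By \eqref{dominate} and Lemma \ref{energy} we may let $\eps \rightarrow 0$ on the left, obtaining
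\[ \int G_{\phi_{k_l},b}\, |\widehat{\nu}_l|^2 = 0. \]
As $l \rightarrow \infty$ the integrands are uniformly bounded and converge pointwise to $G_{Q,b}|\widehat{\nu}|^2$. Their tails are uniformly small, by \eqref{dominate} and the last part of Lemma \ref{energy}. This proves \eqref{vanishing}.
\end{proof}

\subsection{Applying the weight}

Choose a smooth even function $g \geq 0$, supported in $\{|x| \leq 1\}$, with $g(0) > 0$ and $\widehat{g} \geq 0$. (The convolution square of an even bump function will do.) Choose also a smooth even $\chi \geq 0$, supported in $\{\frac{1}{2} \leq |x| \leq 2\}$, with $\sum_{j \geq 0}\chi(2^jx) = 1$ for $0 < |x| \leq 1$.

We apply \eqref{vanishing} with $b(x) = g(x)\chi(2^jx)w(x)h_\theta(Q(x))$ and take real parts. As $b$ and $Q$ are even, this gives $\int F_{j,\theta}|\widehat{\nu}|^2 = 0$, where
\[ F_{j,\theta}(\xi,\eta) := \int g(x)\chi(2^jx)w(x)\, h_\theta(Q(x))\cos(\eta Q(x))\cos(\xi \cdot x)\, dx. \]
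Substitute $x \mapsto 2^{-j}x$. By homogeneity a factor $2^{-js}$ comes out, $\theta$ is replaced by $4^j\theta$, and the amplitude becomes $g(2^{-j}x)\chi(x)w(x)$, each derivative of which is bounded independently of $j$. Thus Lemma \ref{jump-decay} yields
\begin{equation}\label{F-bound} |F_{j,\theta}(\xi,\eta)| \ll 2^{-js}M(2^{-j}\xi,4^{-j}\eta), \end{equation}
uniformly in $j$ and $\theta$. By Lemma \ref{energy},
\[ \sum_{j \geq 0} 2^{-js}\int M(2^{-j}\xi,4^{-j}\eta)\, |\widehat{\nu}|^2 \ll \sum_{j \geq 0} 2^{j(n+2-s-a)} < \infty. \]
Dominated convergence now permits us to let $\theta \rightarrow 0$ and then to sum over $j$. Since $h_\theta(Q) \rightarrow 1_{Q>0}$ almost everywhere and $gw$ is integrable, the outcome is
\begin{equation}\label{final} \int F\, |\widehat{\nu}|^2 = 0, \quad \mbox{where} \quad F(\xi,\eta) := \int W_\eta(x)\, g(x)\cos(\xi \cdot x)\, dx. \end{equation}

The function $g(x)\cos(\xi \cdot x)$ has non-negative Fourier transform, so $F \geq 0$ everywhere by Definition \ref{admissible} (2). But $F$ and $\widehat{\nu}$ are continuous, $F(0,0) > 0$ and $\widehat{\nu}(0) = 1$. This contradicts \eqref{final}, and Proposition \ref{criterion} is proved.

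\part{The constructions}\label{part3}

\section{Construction of the weights}\label{sec6}

\subsection{Definite forms}

For $\alpha,\beta > 0$ and $v \geq 0$, define
\begin{equation}\label{B-def} B_{\alpha,\beta}(v) := \int_0^1 u^{\alpha-1}(1-u)^{\beta-1}\cos\big(vu - \tfrac{1}{2}\pi\alpha\big)\, du. \end{equation}

\begin{lemma}\label{radial}
Suppose that $\alpha + \beta = \frac{m}{2}$ and that $B_{\alpha,\beta}(v) \geq 0$ for all $v \geq 0$. Then $|x|^{-2\beta}\cos(\eta|x|^2)$ is positive-definite on $\R^m$ for every $\eta \in \R$.
\end{lemma}
\begin{proof}
Let $\lambda > 0$ and put $v := \frac{1}{4}|\xi|^2$. Since $\Gamma(\beta)|x|^{-2\beta} = \int_0^\infty t^{\beta-1}e^{-t|x|^2}\, dt$, the Fourier transform of $|x|^{-2\beta}e^{-\lambda|x|^2}$ is $\pi^{m/2}/\Gamma(\beta)$ times
\[ \int_0^\infty t^{\beta-1}(t+\lambda)^{-m/2}e^{-v/(t+\lambda)}\, dt = \lambda^{-\alpha}\int_0^1 u^{\alpha-1}(1-u)^{\beta-1}e^{-vu/\lambda}\, du. \]
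Here we substituted $u = \lambda/(t+\lambda)$. By analytic continuation, the right side gives the transform whenever $\Re\lambda > 0$.

Let $\lambda \rightarrow i\eta$ with $\eta > 0$. The function and its transform both converge as tempered distributions, by dominated convergence. They are even, so we may take real parts, and we find that the transform of $|x|^{-2\beta}\cos(\eta|x|^2)$ is
\[ \frac{\pi^{m/2}}{\Gamma(\beta)}\, \eta^{-\alpha}B_{\alpha,\beta}\Big(\frac{|\xi|^2}{4\eta}\Big) \geq 0. \]
Negative $\eta$ follow by symmetry, and $\eta = 0$ by a passage to the limit.
\end{proof}

The case which matters most is $m = 4$, $\alpha = \beta = 1$. Here
\[ B_{1,1}(v) = \int_0^1 \sin(vu)\, du = \frac{1 - \cos v}{v} \geq 0, \]
and so
\begin{equation}\label{four} |u|^{-2}\cos(\eta|u|^2) \ \mbox{is positive-definite on $\R^4$ for every $\eta$.} \end{equation}

\begin{proof}[Proof of Theorem \ref{weights} \textup{(2)}]
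Take $\alpha = \frac{n}{4} - \frac{1}{100}$, $\beta = \frac{n}{4} + \frac{1}{100}$ and $w(x) = |x|^{-2\beta}$, which has degree $s - n$. Lemma \ref{beta-lemma} shows that $B_{\alpha,\beta} \geq 0$, so $w$ is admissible by Lemma \ref{radial}.
\end{proof}

\subsection{Averaging over semidefinite subspaces}

\begin{proof}[Proof of Theorem \ref{weights} \textup{(1)}]
Let $\rho : [0,1] \rightarrow [0,1]$ be smooth, zero near $0$ and equal to $1$ on $[\frac{1}{2},1]$. Put
\[ w(x) := |x_+|^{2-p}\rho\big(|x_+|^2/|x|^2\big). \]
This is smooth away from $0$, even, and homogeneous of degree $2 - p = s - n$. It equals $|x_+|^{2-p}$ where $Q > 0$. Note that $s = q + 2 \leq \frac{n}{2}$, because $p \geq q+4$. It remains to check positive-definiteness.

For $A$ in the orthogonal group $O(p)$, define an injective linear map $L_A : \R^4 \times \R^q \rightarrow \R^p \times \R^q$ by
\[ L_A(u,z) := \big(A(z,u,0),\, z\big), \]
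where $0$ stands for the last $p - q - 4$ coordinates. Then $Q(L_A(u,z)) = |u|^2$. We claim that, for bounded rapidly decaying measurable $f$,
\begin{equation}\label{average} \int_{Q > 0} f(x)\, |x_+|^{2-p}\, dx = c\int_{O(p)}\int_{\R^4}\int_{\R^q} f(L_A(u,z))\, dz\, \frac{du}{|u|^2}\, dA, \end{equation}
with $c > 0$ and $dA$ the Haar probability measure. To see this, fix $x_- = z$. Each side then defines a rotation-invariant measure in $x_+$, so it suffices to compare the distributions of $|x_+|^2$. On the left, polar coordinates give a constant multiple of Lebesgue measure on $(|z|^2,\infty)$. On the right we have $|x_+|^2 = |z|^2 + |u|^2$, and under $|u|^{-2}du$ the variable $|u|^2$ is distributed as a constant multiple of Lebesgue measure on $(0,\infty)$. Neither constant depends on $z$, and \eqref{average} follows.

Now let $g$ be a Schwartz function with $\widehat{g} \geq 0$. By \eqref{average},
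\[ \int W_\eta\, g = c\int_{O(p)}\int_{\R^4} |u|^{-2}\cos(\eta|u|^2)\, g_A(u)\, du\, dA, \]
where $g_A(u) := \int_{\R^q} g(L_A(u,z))\, dz$. The Schwartz function $g \circ L_A$ is a non-negative superposition of characters, since $g$ is, and hence has non-negative Fourier transform. So does $g_A$, because $\widehat{g}_A(\xi) = \widehat{g \circ L_A}(\xi,0)$. The inner integral is therefore non-negative by \eqref{four}, as required.
\end{proof}

\section{Construction of large avoiding sets}\label{sec7}

We turn to Proposition \ref{lower}.

\subsection{A finite configuration}

The following lemma is the trace-zero construction mentioned in the introduction, modified to allow indefinite forms.

\begin{lemma}\label{finite}
Let $m \geq 2$. For arbitrarily small $\delta > 0$ there is a finite set $P \subset [-1,1]^d$ with
\[ |P| \gg_m \delta^{-(\frac{n}{2}+1)(1 - \frac{1}{m})} \]
such that $|y - Q(x)| \geq \delta$ for every nonzero $(x,y) \in P - P$.
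\end{lemma}
\begin{proof}
Fix a totally real field $K \subset \R$ of degree $m$; constants in this proof may depend on it. Its ring of integers $\mathcal{O}$ embeds as a lattice in $\R^m$, so there is a negative $\lambda \in \mathcal{O}$ whose other $m-1$ conjugates are positive. The rational quadratic form $u \mapsto \Tr(\lambda u^2)$ on $K$ then has signature $(m-1,1)$. Diagonalising it over $\Q$, we find independent $e_1,\dots,e_{m-1} \in \mathcal{O}$ on whose span it is positive definite. Choose also independent $f_1,\dots,f_{m-1} \in \mathcal{O}$ of trace zero.

For a large integer $N$, let $U$ be the set of combinations of the $e_i$ with coefficients in $\{1,\dots,N\}$, and $V$ the set of combinations of the $f_i$ with coefficients in $\{1,\dots,N^2\}$. Let $P$ be the image of $U^n \times V$ under the injective map
\[ (u_1,\dots,u_n,v) \mapsto T_{c/N}\big(u_1,\dots,u_p,\, |\lambda|^{1/2}u_{p+1},\dots,|\lambda|^{1/2}u_n,\, v\big), \]
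where the constant $c > 0$ is small enough that $P \subset [-1,1]^d$. Thus $|P| = N^{(n+2)(m-1)}$.

A nonzero $(x,y) \in P - P$ is the image of a nonzero $(u_1,\dots,u_n,v)$ with $u_i \in U - U$ and $v \in V - V$. We have $y - Q(x) = (c/N)^2\gamma$, where
\[ \gamma := v - \sum_{i \leq p} u_i^2 - \lambda\sum_{i > p} u_i^2 \in \mathcal{O}. \]
If some $u_i$ is nonzero then $\Tr\gamma < 0$, and otherwise $\gamma = v \neq 0$. In either case $\gamma$ is a nonzero algebraic integer. Its conjugates are all $O(N^2)$ and its norm is at least $1$ in modulus, so $|\gamma| \gg N^{-2(m-1)}$. We may therefore take $\delta$ to be a small constant multiple of $N^{-2m}$.
\end{proof}

\subsection{Iteration}

Fix $t \neq n$ with $0 < t < \min(\frac{n}{2} + 2, \frac{3n}{4} + 1)$. Then $t < n+1$ and
\[ t^* := \max(t, 2t - n) < \tfrac{n}{2} + 2. \]
It suffices to find a compact set of dimension at least $t$ which avoids $\Sigma$. Choose $m$ so large that $1 + (\frac{n}{2} + 1)(1 - \frac{1}{m}) > t^*$, and take $\delta$ and $P$ from Lemma \ref{finite}. Put $r := \delta/C_1$, where $C_1$ is a large constant depending only on $n$, and define a set of digits
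\[ D := P + \big\{(0, C_1r^2 i) : i \in \mathbf{Z},\ 0 \leq i \leq 1/4r\big\} \subset [-2,2]^d. \]
The vertical shifts here are at most $\delta/4$, so the sums are all distinct by Lemma \ref{finite}. Taking $\delta$ small enough, we have $r \leq \frac{1}{2}$ and
\begin{equation}\label{many-digits} |D| \geq |P|/4r > r^{-t^*}. \end{equation}
From now on $r$ is fixed.

To each nonempty finite word $a_0 \cdots a_j$ in the alphabet $D$ attach a random vector $\omega_{a_0 \cdots a_j}$, these being independent and uniform on $[-r^2,r^2]^d$. For an infinite word $\mathbf{a} = a_0a_1\cdots$ set
\[ \Pi(\mathbf{a}) := \sum_{j \geq 0} T_r^j\big(a_j + \omega_{a_0 \cdots a_j}\big), \]
and let $E_0$ be the image of $\Pi$, a compact set.

\begin{lemma}\label{avoids}
If $J$ is large enough then $T_r^JE_0$ avoids $\Sigma$, for every choice of the vectors $\omega$.
\end{lemma}
\begin{proof}
Suppose that $\mathbf{a}$ and $\mathbf{a}'$ first differ in position $j$, and write $a_j - a'_j = (x,y)$. Summing a geometric series gives
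\[ \Pi(\mathbf{a}) - \Pi(\mathbf{a}') = T_r^j(x + x', y + y'), \qquad |x'| \ll r, \quad |y'| \ll r^2, \]
with constants depending only on $n$. We claim that
\begin{equation}\label{gap} |y + y' - Q(x + x')| \geq r^2. \end{equation}
If $a_j$ and $a'_j$ come from different points of $P$, then $|y - Q(x)| \geq \frac{3}{4}\delta = \frac{3}{4}C_1r$, and the perturbation $(x',y')$ alters this by $O(r)$. If they come from the same point of $P$, then $x = 0$ and $|y| \geq C_1r^2$, whilst $y' - Q(x') = O(r^2)$. In both cases \eqref{gap} holds if $C_1$ was chosen large enough.

It follows that any nonzero difference $(X,Y)$ of points of $T_r^JE_0$ satisfies
\[ |X| \ll r^k \quad \mbox{and} \quad |Y - Q(X)| \geq r^{2k+2} \]
for some $k \geq J$. By \eqref{normal-form}, $\phi(X) - Q(X) = O(r^{3k})$. Hence $Y \neq \phi(X)$ once $J$ is large.
\end{proof}

\subsection{Dimension}

Proposition \ref{lower} now follows from Lemma \ref{avoids} and the next lemma, whose proof is the energy argument of \cite{jps}.

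\begin{lemma}
Almost surely, $\dim E_0 \geq t$.
\end{lemma}
\begin{proof}
Suppose again that $\mathbf{a}$ and $\mathbf{a}'$ first differ in position $j$, and put $\ell := r^j$. Condition on all of the random vectors except $\omega_{a_0 \cdots a_j}$. The difference $(X,Y) := \Pi(\mathbf{a}) - \Pi(\mathbf{a}')$ is then uniformly distributed on a $2r^2\ell \times 2r^2\ell^2$ box. We claim that
\begin{equation}\label{pair-energy} \E\, |(X,Y)|^{-t} \ll_{r,t} \ell^{-t^*}. \end{equation}
If $t < n$, this follows from $\E|X|^{-t} \ll_{r,t} \ell^{-t}$. If $n < t < n+1$, we have $\int_{\R^n}|(X,Y)|^{-t}\, dX \ll_t |Y|^{n-t}$, and the mean of $|Y|^{n-t}$ over an interval of length $2r^2\ell^2$ is $O_{r,t}(\ell^{2(n-t)})$. Dividing by $(2r^2\ell)^n$ gives the bound $O_{r,t}(\ell^{n-2t})$, which is \eqref{pair-energy}.

Let $\mu$ be the image under $\Pi$ of the uniform product measure on infinite words. Two independent words first differ in position $j$ with probability at most $|D|^{-j}$. By \eqref{pair-energy} and \eqref{many-digits},
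\[ \E\iint |z - z'|^{-t}\, d\mu(z)\, d\mu(z') \ll_{r,t} \sum_{j \geq 0}\big(|D|r^{t^*}\big)^{-j} < \infty. \]
So $E_0$ almost surely carries a probability measure of finite $t$-energy, and any such set has dimension at least $t$ \cite[Theorem 8.7]{mattila}.
\end{proof}

\part{Appendix}

\appendix

\section{An explicit estimate for a beta integral}\label{appA}

Recall the function $B_{\alpha,\beta}$ from \eqref{B-def}.

\begin{lemma}\label{beta-lemma}
If $(\alpha,\beta)$ is $(0.49, 0.51)$ or $(0.74, 0.76)$, then $B_{\alpha,\beta}(v) \geq 0$ for all $v \geq 0$.
\end{lemma}
\begin{proof}
Put $v_0 := \frac{1}{2}\pi(1 + \alpha)$. For $v \leq v_0$ the integrand in \eqref{B-def} is non-negative, so suppose that $v > v_0$. We have $B_{\alpha,\beta}(v) = \Re(e^{-i\pi\alpha/2}I)$, where
\[ I := \int_0^1 u^{\alpha-1}(1-u)^{\beta-1}e^{ivu}\, du. \]
Deform the path into the two vertical rays rising from $0$ and from $1$. Since $\alpha < 1$, the second ray contributes at most $\int_0^\infty t^{\beta-1}e^{-vt}\, dt$ in modulus. Writing $\gamma := 1 - \beta$, we obtain
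\[ B_{\alpha,\beta}(v) \geq \int_0^\infty t^{\alpha-1}e^{-vt}\, \Re(1 - it)^{-\gamma}\, dt - \Gamma(\beta)v^{-\beta}. \]
Next,
\[ \Re(1 - it)^{-\gamma} = \frac{1}{\Gamma(\gamma)}\int_0^\infty u^{\gamma-1}e^{-u}\cos(tu)\, du \geq 1 - \tfrac{1}{2}\gamma(\gamma+1)t^2. \]
Therefore
\begin{equation}\label{beta-lower} \frac{v^\alpha B_{\alpha,\beta}(v)}{\Gamma(\alpha)} \geq 1 - \frac{\alpha(\alpha+1)\gamma(\gamma+1)}{2v^2} - \frac{\Gamma(\beta)}{\Gamma(\alpha)}v^{-1/50}. \end{equation}
The right side increases with $v$, so we need only check it at $v_0$. The digamma function $\psi = \Gamma'/\Gamma$ is concave, which gives $\log\frac{\Gamma(\beta)}{\Gamma(\alpha)} \leq \frac{1}{50}\psi(\frac{\alpha+\beta}{2})$.

In the first case $v_0 > 2.34$, $\log v_0 > 0.85$ and $\psi(\frac{1}{2}) < -1.96$. The two subtracted terms in \eqref{beta-lower} are less than $0.049$ and $e^{-0.056} < 0.946$ respectively. In the second case $v_0 > 2.73$, $\log v_0 > 1$ and $\psi(\frac{3}{4}) < -1.08$, and the two terms are less than $0.026$ and $e^{-0.041} < 0.96$. In both cases their sum is less than $1$.
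\end{proof}

\emph{Remark.} The gap in Theorem \ref{low-dim} cannot be closed by simply taking $\alpha = \beta$. By Poisson's formula for the Bessel function, $B_{\alpha,\alpha}(2v)$ is a positive multiple of $J_{\alpha - 1/2}(v)\cos(v - \frac{1}{2}\pi\alpha)$. When $\alpha = 1$ the two factors have the same zeros. When $\alpha = \frac{1}{2}$ or $\frac{3}{4}$ they do not, and the product changes sign.

\end{document}
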